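\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\pr}{\operatorname{pr}}
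\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\QC}{\operatorname{QC}}

\begin{document}

\title[Undecidability of quasiconformal regularity and rigidity]
{Quasiconformal regularity and rigidity of Carnot groups are undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no algorithm can decide, from the structure constants of a Carnot group, whether all its quasiconformal homeomorphisms are smooth, whether all the globally defined ones are affine, or whether every quasi-isometry of the associated negatively curved homogeneous manifold is at finite distance from an affine map. This holds already in a fixed dimension. It follows from a universality theorem for nonrigid Carnot groups: every homogeneous left invariant linear system of PDEs on a Carnot group is realized by the quasiconformal homeomorphisms of another Carnot group.
\end{abstract}

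\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a Carnot group with graded Lie algebra $\fg=\oplus_j\fg_j$, dilations $\delta_r$ and homogeneous dimension $\nu$, equipped with a Carnot--Carath\'eodory metric. The extension $\hat G=G\rtimes\R$ of $G$ by its dilations has a left invariant metric of negative curvature \cite{heintze}, with ideal boundary $G\cup\{\infty\}$. A map of $G$ is \emph{affine} if it is a graded automorphism followed by a left translation. A map of $\hat G$ is affine if it is an automorphism followed by a left translation.

Ever since Pansu's theorem on quaternionic hyperbolic space \cite{pansu}, a basic problem in geometric mapping theory has been to find out which Carnot groups have the following properties.
\begin{enumerate}[label=(R\arabic*)]
\item Every quasiconformal homeomorphism between open subsets of $G$ is $C^\infty$.
\item Every $C^1$ contact diffeomorphism between open subsets of $G$ is $C^\infty$.
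\item Every quasiconformal homeomorphism $G\to G$ is affine.
\item Every quasi-isometry $\hat G\to\hat G$ is at finite distance from an affine map.
\end{enumerate}

The corresponding infinitesimal problem has an algebraic answer. A Carnot group is called \emph{rigid} if its smooth contact vector fields form a finite dimensional space. By Ottazzi--Warhurst \cite{ow}, this happens exactly when $\ad Z$ has rank at least $2$ for every nonzero $Z$ in the complexified first layer, which can be checked by an algorithm. This criterion does not answer the problem above, because nonrigid groups occur on both sides of it:
\begin{itemize}
\item On a real model filiform group of step at least $3$, the global quasiconformal homeomorphisms are generated by affine maps and by shears depending on an arbitrary Lipschitz function \cite{xie}.
\item On the complex Heisenberg group, contact diffeomorphisms are holomorphic or antiholomorphic \cite{rr}, although they form an infinite dimensional family.
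\end{itemize}
Kleiner, M\"uller and Xie \cite{kmx2} made a general study of the nonrigid case. They proved that, apart from abelian groups and real or complex Heisenberg groups, quasiconformal homeomorphisms virtually preserve a coset foliation. They drew attention to the varying analytical character of the contact system, noted that there was not even a conjectural description of its $C^k$ solutions, and suggested that quasiconformal homeomorphisms might admit a description in the spirit of \cite{xie}.

Our main result is that there is no effective criterion, algebraic or otherwise, for any of (R1)--(R4). We call a Carnot group \emph{rational} if it is given by rational structure constants in a graded basis.

\begin{theorem}\label{thm_main}
None of the properties \textup{(R1)--(R4)} of a rational Carnot group is algorithmically decidable.

More precisely, let $\Sigma\subset\N$ be a recursively enumerable set. There is a computable sequence $G_0,G_1,\ldots$ of nonrigid rational Carnot groups of bounded dimension such that $G_t$ has all four properties if $t\in\Sigma$, and none of them if $t\notin\Sigma$.
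\end{theorem}

The reason is that contact systems of Carnot groups are as complicated as arbitrary linear systems. Let $\QC(G)$ and $\Aff(G)$ be the groups of quasiconformal and of affine homeomorphisms $G\to G$.

\begin{theorem}[See Section~\ref{sec_prelim} for definitions]\label{thm_universal}
Let $P$ be a real graded system on a Carnot group $Q$, and let $k$ be an integer larger than all its weights. There is a Carnot group $G=G_P$ with the following properties.
\begin{enumerate}
\item There is an explicit bijection
\[
\Aff(G)\backslash\QC(G)\;\longleftrightarrow\;\cL_k(P)/\{\text{polynomials in }\cL_k(P)\},
\]
where $\cL_k(P)$ is the space of solutions of $Pu=0$ on $Q$ whose derivatives of total weight $k+1$ are bounded.
\item If $P$ is hypoelliptic, then $G$ satisfies \textup{(R1)--(R4)}. Moreover, every $W^{1,p}_{\mathrm{loc}}$-mapping $G\supset\Omega\to G$, $p>\nu$, with almost everywhere invertible Pansu differential is $C^\infty$.
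\item If $P$ is not hypoelliptic, then $G$ satisfies none of \textup{(R1)--(R4)}. Moreover, for every $N\geq1$ there is a bilipschitz contact diffeomorphism $G\to G$ which is $C^N$ but not $C^\infty$.
\item The dimension of $G$ is bounded in terms of $Q$, $k$ and the list of weights. If $Q$ and $P$ are rational, then $G$ is rational and can be computed from them.
\end{enumerate}
\end{theorem}

Thus the groups $G_P$ do admit a description like the one in \cite{xie}, but the Lipschitz function is replaced by a solution of a system which may be prescribed at will.

\begin{example}
The operator $X^2+Y^2+\ii\gamma[X,Y]$ on the first Heisenberg group is hypoelliptic if and only if $\gamma$ is not an odd integer \cite{fs}. It gives Carnot groups, depending on $\gamma\in\R$, for which (R1)--(R4) fail precisely at the odd integers.
\end{example}

\begin{remark}
We do not address the conjecture that all rigid groups satisfy (R1) \cite[Conjecture 1.1]{kmx2}. We also make no attempt to keep the dimension in Theorem~\ref{thm_main} small; it is very large.
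\end{remark}

We now sketch the proofs.

The group $G_P$ is built from the $k$-jets of solutions of $P$. Full jet spaces were studied as Carnot groups by Warhurst \cite{warhurst} and, over a Carnot base, by Nicolussi Golo--Warhurst \cite{nw}. As in \cite{xie}, each solution acts on the jets by a shear. The main point is to exclude all other mappings, knowing nothing about $P$. We do this by adjoining the derivatives of two polynomials with very few symmetries. They force the Pansu differential to act on the base by a scalar, and they are arranged so that this scalar must be constant. The contact system then becomes exactly linear, and the Helffer--Nourrigat theorem applies to it.

It remains to encode a Diophantine problem $F(\alpha)=0$ in a graded system. It is a familiar idea to substitute the Euler operators $z_l\partial_{z_l}$ for the unknowns; see Denef--Lipshitz \cite{dl}. Used directly it is of no help here, because hypoellipticity also detects the real zeros of $F$ at infinity. We construct instead a system which is elliptic at infinity for every $F$, and which sees $F$ only through an exponentially small quantity. This is the divided difference of $1/\sin\pi s$ at two points far from the real axis which differ by $2F(\alpha)$. By periodicity it vanishes unless $F(\alpha)=0$.

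\subsection*{Suggestions for reading}
Section~\ref{sec_reductions} deduces both theorems from results proved later. The geometric part (Sections~\ref{sec_group} and \ref{sec_mappings}) and the arithmetic part (Sections~\ref{sec_fock} and \ref{sec_diophantine}) are independent, and either may be read right after Section~\ref{sec_prelim}.

\section{Preliminaries}\label{sec_prelim}

Elements of a Lie algebra act on functions as left invariant vector fields. We use $\delta_\lambda$ for all real $\lambda\neq0$, and $0\in\N$.

\subsection{Sobolev mappings and quasi-isometries}\label{subsec_sobolev}
Let $\Omega\subset G$ be open. A $W^{1,p}_{\mathrm{loc}}$-mapping $f:\Omega\to G$, $p>\nu$, is continuous and Pansu differentiable almost everywhere. For $Z\in\fg_1$ it is absolutely continuous on almost every integral curve of $Z$, with velocity $D_Pf(Z)\in L^p_{\mathrm{loc}}$. We call such an $f$ \emph{nondegenerate} if the Pansu differential $D_Pf$ is invertible almost everywhere. Quasiconformal homeomorphisms and $C^1$ contact diffeomorphisms are nondegenerate. If $f$ is quasiconformal, then for some $K$ we have, almost everywhere,
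\begin{equation}\label{eq_qc}
|D_Pf(Z)|\leq K|D_Pf(Z')|\quad\text{for all unit vectors }Z,Z'\in\fg_1.
\end{equation}
For these facts see \cite{pansu,hk} and \cite[Section 2]{kmx1}.

We also use the standard correspondence between quasi-isometries and boundary maps \cite{pansu,paulin}. A quasi-isometry of $\hat G$ induces a homeomorphism $f$ of $G\cup\{\infty\}$, which is quasiconformal on $G\setminus f^{-1}(\infty)$. Two quasi-isometries are at finite distance if and only if they induce the same $f$. Every bilipschitz homeomorphism of $G$ is induced by a quasi-isometry, and the affine maps of $\hat G$ induce exactly the affine maps of $G$.

\subsection{Graded systems}
Let $Q$ be a Carnot group. Let $U=\oplus_jU_j$ be the enveloping algebra of $\fq$, graded so that $U_1=\fq_1$.

\begin{definition}
A \emph{graded system} is a finite matrix $P=(P_{ij})$, together with integer \emph{weights} $d_j$ for the unknowns and $d'_i$ for the equations, such that $P_{ij}\in U_{d_i'-d_j}\otimes\C$. It is \emph{hypoelliptic} if a distribution $u$ is smooth on every open set on which $Pu$ is smooth. It is \emph{Rockland} if $\pi(P)$ is injective on tuples of smooth vectors for every nontrivial irreducible unitary representation $\pi$ of $Q$.

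If $P$ is real, $\cL_k(P)$ denotes the space of real distributions $u$ on $Q$ such that $Pu=0$ and $Du_j\in L^\infty$ for all $j$ and all $D\in U_{k+1-d_j}$.
\end{definition}

Separating real and imaginary parts turns a complex system $P$ into a real one, whose complexification is $P\oplus\bar P$. This does not affect the Rockland condition, as one sees by passing to conjugate representations.

We need the theorem of Helffer--Nourrigat \cite{hn}, in the form for systems with weights given by Dave--Haller \cite[Section 5]{dh}.

\begin{theorem}\label{thm_hn}
A Rockland graded system is hypoelliptic.
\end{theorem}

The following consequences and converse are well known in the scalar case. We write $\cH_\pi^\infty$ for the Fr\'echet space of smooth vectors of $\pi$.

\begin{lemma}\label{lem_rockland}
Let $P$ be a graded system.
\begin{enumerate}
\item If $P$ is Rockland, every solution of $Pu=0$ on $Q$ with polynomial growth is a polynomial.
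\item Let $P$ be Rockland, and let $\pi$ be a unitary representation in which some $X\in\fq_1$ acts as a nonzero scalar. If $u^{(n)}$ are tuples of smooth vectors and $\pi(P)u^{(n)}\to0$ in $\cH_\pi^\infty$, then $\|u^{(n)}\|\to0$.
\item If $P$ is not Rockland, then for every $N$ there is a nonsmooth solution of $Pu=0$ on $Q$ whose left invariant derivatives of order at most $N$ are bounded and continuous.
\end{enumerate}
In particular, $P$ is hypoelliptic if and only if it is Rockland.
\end{lemma}

\begin{proof}
For a tuple of functions $u$ put $u^r_j=r^{d_j}u_j\circ\delta_r$. Then $(Pu^r)_i=r^{d_i'}(Pu)_i\circ\delta_r$.

Suppose $P$ is Rockland, and let $O$ be the unit ball. By Theorem~\ref{thm_hn}, the Fr\'echet space $\{u\in C^0(O)\mid Pu\in C^\infty(O)\}$ is contained in $C^\infty(O)$. By the closed graph theorem, for each $D\in U$ there are $C$ and $L$ with
\begin{equation}\label{eq_interior}
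|Du(e)|\leq C\big(\|u\|_{C^0(O)}+\|Pu\|_{C^L(O)}\big).
\end{equation}

(1). Apply \eqref{eq_interior} to $u^r$ and let $r\to\infty$. This gives $Du(e)=0$ whenever $D$ is homogeneous of sufficiently high degree, depending only on the order of growth. The same holds for the left translates of $u$, so $u$ is a polynomial.

(2). Let $u$ be a tuple of smooth vectors and $\xi$ a unit vector. Apply \eqref{eq_interior}, with $D=X$, to the rescaling of $q\mapsto\langle\pi(q)u,\xi\rangle$. Taking the supremum over $\xi$ gives
\[
r\max_jr^{d_j}\|u_j\|\leq C\max_jr^{d_j}\|u_j\|+C_r\,\rho(\pi(P)u),
\]
where $\rho$ is a continuous seminorm and $C$ is independent of $r$. Take $r=2C$.

(3). A nonzero element of $\ker\pi(P)$ has a nonconstant matrix coefficient $u$. This is a solution, and it is bounded together with all its left invariant derivatives. Let $\mathcal B$ be the Banach space of solutions with bounded continuous left invariant derivatives up to order $N$. If $\mathcal B\subset C^\infty$, the closed graph theorem gives $|Dv(e)|\leq C_D\|v\|_{\mathcal B}$ for $v\in\mathcal B$. Since $\|u^r\|_{\mathcal B}$ grows polynomially in $r$, the argument for (1) shows that $u$ is a polynomial. This is impossible, as $u$ is bounded and nonconstant.
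\end{proof}

\subsection{Mautner's argument}

\begin{lemma}\label{lem_mautner}
Let $A\subset\fg$ be an abelian ideal, and let $\varphi$ be a uniformly continuous function on $G$. The elements $a\in A$ such that $\varphi(g\exp ta)=\varphi(g)$ for all $g$ and $t$ form an ideal of $\fg$.
\end{lemma}

\begin{proof}
They form a subspace. Let $a$ be one of them, let $X\in\fg$, and put $c_\varepsilon=\exp(\varepsilon X)\exp(a/\varepsilon)\exp(-\varepsilon X)\exp(-a/\varepsilon)$. As $\varepsilon\to0$ we have $\varphi(gc_\varepsilon)\to\varphi(g)$ by uniform continuity, and $c_\varepsilon\to\exp[X,a]$ because $A$ is an abelian ideal.
\end{proof}

The lemma applies in particular to matrix coefficients of unitary representations.

\section{Proofs of the main theorems}\label{sec_reductions}

In this section we prove Theorems~\ref{thm_main} and \ref{thm_universal}, assuming the results of the later sections.

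\begin{proof}[Proof of Theorem~\ref{thm_universal}]
The group $G$ is constructed in Section~\ref{sec_group} by linear algebra in spaces of bounded dimension, which gives (4). Assertion (1) is Proposition~\ref{prop_global}.

Suppose $P$ is hypoelliptic, and hence Rockland. Nondegenerate mappings are smooth by Proposition~\ref{prop_regularity}, which gives (R1) and (R2). Elements of $\cL_k(P)$ have polynomial growth, so they are polynomials by Lemma~\ref{lem_rockland}(1). Hence (1) gives (R3). By Lemma~\ref{lem_qi}, (R3) is equivalent to (R4).

Suppose $P$ is not hypoelliptic. Then the first order system \eqref{eq_jet} is not Rockland, by Lemma~\ref{lem_jets}(2). Let $h$ be a nonsmooth real solution of \eqref{eq_jet} given by Lemma~\ref{lem_rockland}(3). By Lemma~\ref{lem_shear}, the shear $S_h$ is a bilipschitz $C^N$ contact diffeomorphism. It is not smooth, so (R1)--(R3) fail, and with them (R4).
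\end{proof}

The second ingredient is proved in Section~\ref{sec_diophantine}.

\begin{proposition}\label{prop_diophantine}
Given $F_1,\ldots,F_m\in\Z[\alpha_1,\ldots,\alpha_n]$ of degree at most $2$, one can compute a rational graded system $P$ on a rational Carnot group $Q$ which is Rockland if and only if the $F_i$ have a common zero in $\N^n$. The group $Q$ and the list of weights depend only on $n$ and $m$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{mat}, there is an integer polynomial $F$ such that $t\in\Sigma$ if and only if $F(t,\cdot)$ has a zero in natural numbers. Introducing new unknowns for products, we replace $F$ by finitely many polynomials $F_i(t,\alpha)$ of degree at most $2$. Let $P_t$ be the system which Proposition~\ref{prop_diophantine} attaches to the $F_i(t,\cdot)$.

Add to $P_t$ one more unknown, subject only to the sub-Laplace equation. This does not change whether $P_t$ is hypoelliptic, and it makes the space of smooth solutions infinite dimensional. Put $G_t=G_{P_t}$, with $k$ independent of $t$. By Lemma~\ref{lem_jets} the system \eqref{eq_jet} has an infinite dimensional space of smooth solutions $h$. Each gives a contact flow $s\mapsto S_{sh}$, so $G_t$ is nonrigid. The other assertions about $G_t$ follow from Theorem~\ref{thm_universal}. Taking $\Sigma$ nonrecursive proves undecidability.
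\end{proof}

\section{The Carnot group of a linear system}\label{sec_group}

In this section and the next we fix $Q$, $P$ and $k$ as in Theorem~\ref{thm_universal}.

\subsection{Jets of solutions}
Let $M$ be the graded left $U$-module with generators $\epsilon_j$ of degree $d_j$ and relations $\sum_jP_{ij}\epsilon_j=0$. Solutions of $Pu=0$ in a $U$-module $\mathcal E$ are the same as homomorphisms $H:M\to\mathcal E$. Put
\[
T=\bigoplus_{j<k}\{\mu\in M_j\mid U_{k-j}\,\mu=0\},\qquad M'=M/T.
\]
Here $T$ is a finite dimensional graded submodule, and $M'$ has a presentation with generators and relations in degrees less than $k$. Let
\[
V=(M'/M'_{>k})^*=\bigoplus_{j\geq1}V_j,\qquad V_j=(M'_{k+1-j})^*,
\]
with the action $[X,\xi](\mu)=-\xi(X\mu)$ of $\fq$. Then
\begin{equation}\label{eq_module}
[\fq_1,V_j]=V_{j+1},\qquad\text{and no nonzero element of $V_1$ commutes with $\fq_1$.}
\end{equation}
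The first assertion holds because $\fq_1$ kills no nonzero element of $M'$ of degree less than $k$, by the definition of $T$. The second holds because $M'_k=\fq_1M'_{k-1}$.

For $h\in\mathcal E\otimes V$ write $\nabla_Xh=Xh+[X,h]$, and consider the graded system
\begin{equation}\label{eq_jet}
\nabla_Xh\in\mathcal E\otimes V_1\quad\text{for all }X\in\fq_1.
\end{equation}
In components it reads $Xh_{j+1}+[X,h_j]=0$ for $j\geq1$.

\begin{lemma}\label{lem_jets}
\mbox{}
\begin{enumerate}
\item Restriction to degrees at most $k$ identifies homomorphisms $M'\to\mathcal E$ with solutions of \eqref{eq_jet}.
\item The system \eqref{eq_jet} is Rockland if and only if $P$ is.
\item Every distributional solution $H$ of $P$ on $Q$ is the sum of a solution which kills $T$ and a polynomial solution which kills $M_{\geq k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1). View $h$ as a linear map $M'_{\leq k}\to\mathcal E$. Then \eqref{eq_jet} says that $h(X\mu)=Xh(\mu)$ when $\deg\mu<k$. Define a homomorphism on the free module by $\epsilon_j\mapsto h(\epsilon_j)$. By induction on the degree it agrees with $h$ in degrees at most $k$. It therefore kills the relations of $M'$, and is the unique extension of $h$.

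(2). If $H:M\to\cH_\pi^\infty$ does not kill $T$, then a homogeneous element of $T\setminus\ker H$ of maximal degree is mapped to a nonzero invariant vector. So for $\pi$ nontrivial and irreducible every $H$ factors through $M'$, and (1) applies.

(3). Elements of $H(T)$ are killed by $U_j$ for large $j$, so they are polynomials. Choose $\xi\in M^*$ which vanishes on $M_{\geq k}$ and satisfies $\xi(\mu)=H(\mu)(e)$ for $\mu\in T$. Then $H_\xi(\mu)(\exp Y)=\xi(e^Y\mu)$ defines a polynomial solution which kills $M_{\geq k}$. For $\mu\in T$, the polynomial $(H-H_\xi)(\mu)$ vanishes at $e$ together with all its derivatives, so it is zero.
\end{proof}

\subsection{The group and its automorphisms}
Let $\fb=\R^2\oplus\fq$, with $\R^2$ in the first layer. Choose a basis $X_1,X_2$ of $\R^2$ and a basis $X_3,\ldots,X_r$ of $\fq_1$, and let $x^1,\ldots,x^r$ be the dual basis. We let $\R^2$ act trivially on $V$. Let $s$ be an upper bound for the step of $\fq\ltimes V$ which depends only on $Q$, $k$ and the weights.

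For $i=1,2$, let $\Theta_i$ be a product of powers of the linear forms
\[
x^i,\quad x^3,\ \ldots,\ x^r,\quad x^i+x^3+\cdots+x^r,
\]
with pairwise distinct positive exponents. Choose them so that the degrees $n_i=\deg\Theta_i$ satisfy $s<n_1<n_2$. Note that $\Theta_1$ does not involve $x^2$, and $\Theta_2$ does not involve $x^1$. A translation which preserves $\Theta_i$ preserves each hyperplane of its zero set. Hence
\begin{equation}\label{eq_partials}
\partial_X\Theta_i=0\quad\Longleftrightarrow\quad x^i(X)=x^3(X)=\cdots=x^r(X)=0.
\end{equation}

Let $W^i_j$ be the span of the partial derivatives of $\Theta_i$ of order $j-1$, and $W^i=\oplus_jW^i_j$. This is a graded $\fb$-module, on which $X\in\fb_1$ acts by $\partial_X$ and the higher layers act by zero.

\begin{definition}
Let $A=V\oplus W^1\oplus W^2$, viewed as an abelian Lie algebra, and let $\fg=\fb\ltimes A$. We define $G=G_P=B\ltimes\exp A$ to be the simply connected group with Lie algebra $\fg$.
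\end{definition}

The assertions \eqref{eq_module} hold with $\fb$ and $A$ in place of $\fq$ and $V$. In particular $G$ is a Carnot group, with first layer $\fb_1\oplus A_1$.

\begin{lemma}\label{lem_aut}
Every graded automorphism $\Phi$ of $\fg$ preserves $A$, and induces a dilation $\delta_\lambda$, $\lambda\neq0$, on $\fb=\fg/A$.
\end{lemma}

\begin{proof}
The sum $\oplus_{j>s}\fg_j$ lies in $A$, so it commutes with $A_1$. If $X\in\fb_1$ commutes with it, then $\partial_X$ kills all derivatives of $\Theta_i$ of order $n_i-1$. Thus $\partial_X\Theta_i=0$ for $i=1,2$, and $X=0$ by \eqref{eq_partials}. So $A_1$ is the centralizer of $\oplus_{j>s}\fg_j$ in $\fg_1$. It follows that $\Phi$ preserves $A_1$ and the ideal $A$ which it generates.

Let $\bar\Phi$ be the induced map of $\fb_1$. For $X\in\fb_1$ we have
\begin{equation}\label{eq_ad}
(\ad X)^{n_i}\Theta_i=n_i!\,\Theta_i(X)\,\mathbf 1_i,
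\end{equation}
where $\mathbf 1_i\in W^i$ is the constant polynomial. The operator $(\ad X)^{n_1}$ kills $V_1$, and the common kernel in $A_1$ of the operators $(\ad X)^{n_2}$ is $V_1\oplus\R\Theta_1$. The latter space is therefore invariant under $\Phi$. Applying $\Phi$ to \eqref{eq_ad} now gives
\[
\Theta_i(X)\,\Phi(\mathbf 1_i)=c_i\,\Theta_i(\bar\Phi X)\,\mathbf 1_i,
\]
where $c_i$ is the $\Theta_i$-coefficient of $\Phi\Theta_i$. Hence $\Theta_i\circ\bar\Phi$ is a multiple of $\Theta_i$.

Since the exponents are distinct, unique factorization shows that every linear factor of $\Theta_i$ is an eigenvector of $\bar\Phi^*$. The sum $x^i+x^3+\cdots+x^r$ is an eigenvector, so its summands have the same eigenvalue. Thus $\bar\Phi$ is a scalar.
\end{proof}

The next lemma will show that the summands $W^i$ contribute no new solutions.

\begin{lemma}\label{lem_w}
Let $\mathcal E$ be a $\fb$-module, and suppose $h\in\mathcal E\otimes W^i$ satisfies $Xh_2+[X,h_1]=0$ for all $X\in\fb_1$. Then $Xh_1=0$ for all $X\in\fb_1$.
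\end{lemma}

\begin{proof}
By \eqref{eq_partials}, the polynomials $\partial_l\Theta_i$, $l\in\{i,3,\ldots,r\}$, form a basis of $W^i_2$. Write $h_1=t\otimes\Theta_i$ and $h_2=\sum_lh^l\otimes\partial_l\Theta_i$. Then $X_jh^l=-\delta_{jl}t$. Given $j$, choose $l\neq j$ in this index set with $[X_j,X_l]=0$: take $l=i$ if $j\neq i$, and $l=3$ otherwise. Then $X_jt=-X_jX_lh^l=-X_lX_jh^l=0$.
\end{proof}

\section{Mappings of the group \texorpdfstring{$G_P$}{GP}}\label{sec_mappings}

\subsection{Linearization of the contact system}
For a function $v$ with values in $A$ and for $Z\in\fg$, write again $\nabla_Zv=Zv+[Z,v]$. We have $[\nabla_Z,\nabla_{Z'}]=\nabla_{[Z,Z']}$. Since $A$ is an abelian ideal, the map $g\mapsto g\exp v(g)$ has velocity
\begin{equation}\label{eq_velocity}
Z+\nabla_Zv
\end{equation}
along the integral curves of $Z$, in the left invariant frame.

\begin{proposition}\label{prop_linear}
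Let $\Omega\subset G$ be open and connected, and let $f:\Omega\to G$ be nondegenerate. Then $D_Pf$ induces the same dilation $\delta_\lambda$ of $\fb$ at almost every point. Moreover
\[
f(g)=b\,\delta_\lambda\big(g\exp v(g)\big),
\]
where $b\in B$, and $v:\Omega\to A$ is a continuous distributional solution of
\begin{equation}\label{eq_contact}
Zv_{j+1}+[Z,v_j]=0\qquad\text{for all }Z\in\fg_1,\ j\geq1.
\end{equation}
\end{proposition}

\begin{proof}
View $x^i$ as a homomorphism $G\to\R$, and put $y^i=x^i\circ f$. By Lemma~\ref{lem_aut} there is a function $\lambda\in L^p_{\mathrm{loc}}$ such that $Zy^i=\lambda\,x^i(Z)$ for $Z\in\fg_1$. Suppose $x^i(Z)=0$ and $[Z,X_i]=0$. Then, as distributions,
\[
Z\lambda=ZX_iy^i=X_iZy^i=0.
\]
With $i=1$ this applies to $X_2,\ldots,X_r$, to $V_1$ and to $\Theta_2$. With $i=2$ it applies to $X_1$ and $\Theta_1$. These span $\fg_1$, so $\lambda$ is constant.

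Composing with a dilation, we may assume $\lambda=1$. Let $\pr:G\to B$ be the projection. Then $\pr\circ f$ and $\pr$ have the same Pansu differential. So $\pr(f(g))\pr(g)^{-1}$ is constant along almost every horizontal segment, and by continuity it is constant. After a left translation we therefore have $f(g)=g\exp v(g)$, where $v$ takes values in $A$. Finally, \eqref{eq_contact} says that the velocity \eqref{eq_velocity} is horizontal.
\end{proof}

If $f$ is quasiconformal, then $\lambda$ is an eigenvalue of $D_Pf|_{\fg_1}$, and \eqref{eq_qc} gives
\begin{equation}\label{eq_lipschitz}
\big\|D_Pf|_{\fg_1}\big\|\leq K|\lambda|\quad\text{almost everywhere in }\Omega.
\end{equation}

\subsection{Regularity}

\begin{proposition}\label{prop_regularity}
If $P$ is Rockland, every nondegenerate mapping $G\supset\Omega\to G$ is smooth.
\end{proposition}

\begin{proof}
Give $v_j$ the weight $-j$, so that \eqref{eq_contact} is a graded system on $G$. By Proposition~\ref{prop_linear} and Theorem~\ref{thm_hn}, it suffices to show that it is Rockland.

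Let $\pi$ be a nontrivial irreducible unitary representation of $G$, and suppose $v\in\cH_\pi^\infty\otimes A$ is a nonzero solution. The system decouples, so we may assume that $v$ lies in one of the three summands. If $v_1=0$, the first nonzero component of $v$ would be invariant. Hence $v_1\neq0$, and so $v_2\neq0$ by \eqref{eq_module}.

By \eqref{eq_contact}, $A_1$ kills $v_2$. By Lemma~\ref{lem_mautner}, $v_2$ is fixed by $\exp A$. The vectors fixed by a normal subgroup form an invariant subspace, so $\pi$ factors through $B$.

If $v$ lies in the summand $W^i$, then $v_1$ is invariant by Lemma~\ref{lem_w}, a contradiction. If $v$ lies in the summand $V$, then $v_2$ is also killed by $X_1$ and $X_2$, so $\pi$ factors through $Q$. Now $v$ solves \eqref{eq_jet}, contradicting Lemma~\ref{lem_jets}(2).
\end{proof}

\subsection{Global quasiconformal homeomorphisms}
Let $\bar g\in Q$ denote the image of $g\in G$. For a solution $h:Q\to V$ of \eqref{eq_jet}, define the \emph{shear}
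\[
S_h(g)=g\exp h(\bar g).
\]
Then $S_hS_{h'}=S_{h+h'}$. By \eqref{eq_velocity}, $S_h$ is a contact diffeomorphism if $h$ is $C^1$.

\begin{lemma}\label{lem_shear}
Let $h$ be a distributional solution of \eqref{eq_jet} on $Q$ with $\nabla_Xh\in L^\infty$ for all $X\in\fq_1$. Then $S_h$ is bilipschitz. It is affine if and only if $h$ is a polynomial.
\end{lemma}

\begin{proof}
Since $\nabla_Xh=Xh_1$, the function $h_1$ is Lipschitz, and inductively each $h_j$ is locally Lipschitz. Averaging left translates of $h$ gives smooth solutions which converge to $h$ locally uniformly and satisfy the same bound. Their shears are uniformly Lipschitz by \eqref{eq_velocity}. So $S_h$ and its inverse $S_{-h}$ are Lipschitz.

Affine maps are polynomial. Conversely, if $h$ is a polynomial, then the bounded polynomials $\nabla_Xh$ are constant. So $S_h$ has constant Pansu differential, and is affine.
\end{proof}

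\begin{proposition}\label{prop_global}
Every quasiconformal homeomorphism $f:G\to G$ is a shear as in Lemma~\ref{lem_shear} followed by an affine map. This gives the bijection in Theorem~\ref{thm_universal}(1).
\end{proposition}

\begin{proof}
By Proposition~\ref{prop_linear} we may assume that $f(g)=g\exp v(g)$. By \eqref{eq_lipschitz}, $f$ is Lipschitz and $\nabla_Zv$ is bounded for $Z\in\fg_1$. We identify $A$ with $\exp A$.

\emph{Step 1. The function $v$ is affine on the cosets of $A$.} For $a\in A$ put $v_a(g)=v(ga)-v(g)$. Then $f(g)^{-1}f(ga)=\exp(a+v_a(g))$. Since $f$ is Lipschitz and right translation by $a$ is uniformly continuous, $v_a$ is bounded and uniformly continuous. For $j\geq2$, \eqref{eq_contact} shows that $v_j$, and hence $(v_a)_j$, is invariant under right translation by $A_1$. By Lemma~\ref{lem_mautner}, $(v_a)_j$ is invariant under $A$. So $v_j$ is affine on cosets; that is, $aa'v_j=0$ for all $a,a'\in A$, viewed as vector fields.

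Since $A$ is an ideal, the distributions $Zv_2=-[Z,v_1]$ have the same property, and then so does $v_1$, by \eqref{eq_module}. Therefore
\[
v(ga)=v(g)+C(g)a,
\]
where $C:G\to\operatorname{End}(A)$ is bounded and constant on cosets of $A$.

\emph{Step 2. The function $C$ is constant.} For $X\in\fb_1$ and $a\in A$ we have
\[
a(\nabla_Xv)=\nabla_X\nabla_av-\nabla_{[X,a]}v=(XC)a+[X,Ca]-C[X,a].
\]
The right side is constant on cosets of $A$, and $\nabla_Xv$ is bounded, so both sides vanish. Thus $XC=[C,\ad X]$. By nilpotency, all horizontal derivatives of $C$ of high order vanish. So $C$ is a bounded polynomial, hence constant, and it commutes with $\ad\fb$.

On $A_1$ we have $1+C=D_Pf$, which is an isomorphism of $A_1$. Therefore $\mathrm{id}_{\fb}\oplus(1+C)$ is a graded automorphism. Composing $f$ with its inverse, we may assume that $C=0$.

\emph{Step 3. Conclusion.} Now $v$ is a function on $B$. By Lemma~\ref{lem_w}, its component $v'$ in $W^1\oplus W^2$ satisfies $\nabla v'=0$. So $v'(g)=\Ad(g^{-1})v'(e)$, and we can remove $v'$ by a left translation. Then $v$ takes values in $V$. For $i=1,2$ we have $X_iv_j=0$ when $j\geq2$. Also $[X,X_iv_1]=-XX_iv_2=0$ for $X\in\fq_1$, so $X_iv_1=0$. Hence $v$ comes from a function $h$ on $Q$, and $f=S_h$.

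By Lemma~\ref{lem_jets}(1), the functions $h$ in Lemma~\ref{lem_shear} correspond to those elements of $\cL_k(P)$ which kill $T$. By Lemma~\ref{lem_jets}(3), these represent every class modulo polynomials. Finally, $S_h$ and $S_{h'}$ lie in the same coset of $\Aff(G)$ if and only if $S_{h-h'}$ is affine, which by Lemma~\ref{lem_shear} means that $h-h'$ is a polynomial.
\end{proof}

\begin{lemma}\label{lem_qi}
For $G=G_P$, properties \textup{(R3)} and \textup{(R4)} are equivalent.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop_global}, every element of $\QC(G)$ is bilipschitz. In view of Subsection~\ref{subsec_sobolev}, it suffices to show that the boundary map $f$ of any quasi-isometry fixes $\infty$.

Suppose $f(g_0)=\infty$ with $g_0\in G$. Then \eqref{eq_lipschitz} holds on the connected set $G\setminus\{g_0\}$, so $f$ increases lengths of curves in this set by at most a fixed factor. Every point $g\neq g_0$ near $g_0$ is joined to a fixed compact subset of $G\setminus\{g_0\}$ by a horizontal segment of length $1$ which avoids $g_0$. Hence $f$ is bounded near $g_0$, a contradiction.
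\end{proof}

\section{Elliptic systems for entire functions}\label{sec_fock}

In this section we show how to produce a graded system whose Rockland condition is decided in a single, explicit representation.

Write the coordinates of $\C^{n+m}$ as $\zeta=(\zeta_a)=(z_1,\ldots,z_n,\beta_1,\ldots,\beta_m)$, and put
\[
\phi=\sum_l|z_l|^2+\frac32\sum_i|\beta_i|^4.
\]
Let $\cF$ be the Fr\'echet space of entire functions $u$ such that $e^{-\phi/2}u$ is a Schwartz function.

We give $z_l$, $\partial_{z_l}$ and $\beta_i$ the weight $1$, and $\partial_{\beta_i}$ the weight $3$. The purpose of the quartic term in $\phi$ is that $\beta_i\partial_{\beta_i}$ then has the same weight as $(z_l\partial_{z_l})^2$. The \emph{symbol} of a holomorphic differential operator with polynomial coefficients and weight at most $d$ is obtained from its terms of weight $d$ by the substitution
\[
\partial_{z_l}\mapsto\partial_{z_l}\phi=\bar z_l,\qquad\partial_{\beta_i}\mapsto\partial_{\beta_i}\phi=3\beta_i\bar\beta_i^2.
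\]
Symbols are multiplicative. A matrix $\mathsf S$ of such operators is \emph{elliptic} if there are integers $d_j,d_i'$ such that $\mathsf S_{ij}$ has weight at most $d_i'-d_j$, and the matrix of symbols is injective at every $\zeta\neq0$.

\begin{lemma}\label{lem_transfer}
There is a rational Carnot group $Q$, depending only on $n$ and $m$, with the following property. From an elliptic matrix $\mathsf S$ with coefficients in $\mathbb Q(\ii)$, and its weights, one can compute a rational graded system $P$ on $Q$ such that:
\begin{enumerate}
\item If $\mathsf S$ is injective on tuples in $\cF$, then $P$ is Rockland.
\item If $P$ is Rockland, and $u^{(j)}$ are tuples in $\cF$ with $\mathsf Su^{(j)}\to0$ in $\cF$, then $u^{(j)}\to0$ in $L^2(e^{-\phi})$.
\end{enumerate}
The list of weights of $P$ depends only on $n$, $m$ and that of $\mathsf S$.
\end{lemma}

\begin{proof}
\emph{The group.} Let $\cA$ be the graded complex algebra with generators $\tau,\zeta_a,\bar\zeta_a,D_a,\bar D_a$ of degree $1$, and relations
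\[
[D_a,\zeta_a]=[\bar D_a,\bar\zeta_a]=\tau^2,\qquad
[D_a,\bar D_a]=\begin{cases}\tau^2&\text{if }\zeta_a=z_l,\\6\beta_i\bar\beta_i&\text{if }\zeta_a=\beta_i,\end{cases}
\]
all other pairs of generators commuting. It has an involution given by $\tau^*=\tau$, $\zeta_a^*=\bar\zeta_a$, $D_a^*=-\bar D_a$. Let $\fq$ be the free nilpotent Lie algebra of step $4$ on the real space $\fq_1=\{X\in\cA_1\mid X^*=-X\}$.

Commutators of length $5$ in the generators of $\cA$ vanish. So there is a graded surjection $U\otimes\C\to\cA$ which respects the involutions. Its kernel $J$ is the two-sided ideal generated by the relations. As a left ideal, $J$ is generated by the relations and their iterated commutators with the generators. Only finitely many of these are nonzero.

\emph{The representation $\pi_0$.} Let $\cA$ act on functions on $\C^{n+m}$ by
\[
\tau=1,\qquad D_a=\partial_a-\partial_a\phi,\qquad\bar D_a=\bar\partial_a,
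\]
with $\zeta_a$ and $\bar\zeta_a$ acting by multiplication. When $\tau=1$, the relations are the canonical commutation relations for $\zeta_a,\bar\zeta_a,D_a+\partial_a\phi,\bar D_a$. Thus $\cA/(\tau-1)$ is a Weyl algebra, and in particular it is simple.

After conjugation by $e^{-\phi/2}$, each element of $\fq$ acts as a constant real vector field plus $\ii$ times a real polynomial. So the action integrates to a unitary representation $\pi_0$ of $Q$ on $L^2(e^{-\phi})$. A bounded operator commuting with $\pi_0$ is multiplication by a translation invariant function, so $\pi_0$ is irreducible. Its smooth vectors are the $u$ for which $e^{-\phi/2}u$ is a Schwartz function.

\emph{The system.} In each monomial of $\mathsf S_{ij}$ substitute
\[
\partial_{z_l}\mapsto D_{z_l}+\bar z_l,\qquad\partial_{\beta_i}\mapsto\tau^2D_{\beta_i}+3\beta_i\bar\beta_i^2,
\]
and multiply by the power of $\tau$ which raises the degree to $d_i'-d_j$. Lift the resulting entries to homogeneous elements of $U\otimes\C$. Let $P$ consist of these equations, the equations $\bar D_au_j=0$, and finitely many homogeneous equations expressing $Ju_j=0$. At the end we separate real and imaginary parts, but we may argue with the complex system.

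On tuples in $\cF$, the operator $\pi_0(P)$ is $\mathsf S$ together with some zero rows. So (2) follows from Lemma~\ref{lem_rockland}(2), with $X=\ii\tau$. Also, $\ker\pi_0(P)$ is the kernel of $\mathsf S$ in $\cF$.

To prove (1), let $\pi$ be a nontrivial irreducible unitary representation, and suppose $\pi(P)u=0$ with some $u_j\neq0$. The ideal $J$ is invariant under $\Ad$, so it kills the dense span of the orbit of $u_j$. As $J^*=J$, it kills $\cH_\pi^\infty$. Thus $\cA$ acts on $\cH_\pi^\infty$. By Schur's lemma, an element of $\fq_1$ whose action commutes with that of $\cA$ acts as a scalar. In particular, $\tau$ acts as a real scalar.

\emph{Case 1. $\tau=0$.} Then the $\zeta_a$, $D_{z_l}$ and their adjoints act as scalars, and $\bar D_{z_l}u_j=0$ forces $D_{z_l}=0$. So $u$ is killed by the symbol of $\mathsf S$ at $\zeta$, and ellipticity gives $\zeta=0$. Now the $D_{\beta_i}$ are scalars too, and vanish for the same reason. Hence $\pi$ is trivial, a contradiction.

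\emph{Case 2. $\tau\neq0$.} Since $P$ is graded, we may compose $\pi$ with a dilation and assume $\tau=1$. As $\cA/(\tau-1)$ is simple, $\pi$ and $\pi_0$ have the same annihilator in $U\otimes\C$. An irreducible unitary representation of a simply connected nilpotent Lie group is determined up to equivalence by this annihilator \cite{dixmier}. So $\pi\simeq\pi_0$, and $\mathsf S$ is not injective on $\cF$.
\end{proof}

\section{Encoding Diophantine equations}\label{sec_diophantine}

In this section we prove Proposition~\ref{prop_diophantine}. We retain the notation of Section~\ref{sec_fock}.

\subsection{Overview of the proof}
We construct an elliptic matrix $\mathsf S$ with two blocks. The first block has a one dimensional space of solutions $\C y_0$. From $y_0$ we produce a function $f_0$, and we exhibit a linear functional $\ell$ such that $\ell(f_0)$ counts the common zeros of the $F_i$ with positive weights. The second block is an inhomogeneous equation with right side $f_0$, which can be solved only if $\ell(f_0)=0$. Thus a common zero destroys the kernel of $\mathsf S$.

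\subsection{Set-up}
Choose an integer $c$ so large that $E(\alpha)=c(1+\sum_l\alpha_l^2)$ satisfies
\begin{equation}\label{eq_E}
E\geq4|F_i|+4\quad\text{on }\R^n,\text{ for all }i.
\end{equation}
Put $N_l=z_l\partial_{z_l}$, $N=(N_1,\ldots,N_n)$, $w_i=\beta_i^4$ and $\vartheta_i=\frac14\beta_i\partial_{\beta_i}$. On functions of $w_i$ we have $\vartheta_i=w_i\partial_{w_i}$. Define
\begin{gather*}
T_i(s)=\vartheta_i-\tfrac12w_i+s,\qquad p=\ii E(N),\qquad p_i=p+2F_i(N),\\
\Pi_i=T_i(p)\,T_i(p_i)\,T_i(1-p)\,T_i(1-p_i),\\
\Delta_i=T_i(1-p)\,T_i(1-p_i)-T_i(p)\,T_i(p_i).
\end{gather*}
All these operators commute. For each coordinate $\zeta_a$ define also
\[
(R_a,L_a)=\begin{cases}(z_l-1,\ \partial_{z_l}N_l^7)&\text{if }\zeta_a=z_l,\\(w_i-\vartheta_i-1,\ \partial_{\beta_i}^4)&\text{if }\zeta_a=\beta_i.\end{cases}
\]
In both cases $R_aL_a$ has weight $16$. Let $\mathsf S$ be the following system in the unknowns $y,v_1,\ldots,v_{n+m}$:
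\begin{gather}
\partial_{\beta_i}\Pi_iy=0,\qquad(\partial_{z_l}-1)\Pi_1\cdots\Pi_my=0,\label{eq_first}\\
L_av_b=L_bv_a,\qquad\sum_aR_av_a=\Delta_1\cdots\Delta_my.\label{eq_second}
\end{gather}

\begin{lemma}
The system $\mathsf S$ is elliptic, with weights depending only on $n$ and $m$.
\end{lemma}

\begin{proof}
Give $y$ the weight $0$, and $v_a$ the weight of $L_a$ plus $8m$. The last equation then has weight $16+8m$, so the term in $y$ does not contribute to its symbol. The symbol is therefore block diagonal.

Let $E^\circ$ and $F_i^\circ$ be the quadratic parts of $E$ and $F_i$, evaluated at $(|z_l|^2)_l$. By \eqref{eq_E} we have $|2F_i^\circ|\leq E^\circ/2$. Each factor of $\Pi_i$ has weight $4$ and symbol
\[
\tfrac34|w_i|-\tfrac12w_i\pm(\ii E^\circ+2\varepsilon F_i^\circ),\qquad\varepsilon\in\{0,1\}.
\]
Since $|x\pm\ii x'|\geq\frac45x+\frac35x'$ for real $x,x'$, its modulus is at least $(\frac35-\frac12)(|w_i|+E^\circ)$. So if $\beta_i\neq0$, the first equation in \eqref{eq_first} has nonzero symbol, and if $z_l\neq0$, the second one does.

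Write $\sigma$ for the symbol. At $\zeta\neq0$ the vector $(\sigma(L_a))_a$ is nonzero, and it spans the kernel of the symbol of the equations $L_av_b=L_bv_a$. It remains to see that $\sum_a\sigma(R_aL_a)\neq0$. The summands are $|z_l|^{16}$ and $81(w_i-\frac34|w_i|)w_i\bar w_i^2$, and the latter has real part at least $\frac{81}4|w_i|^4$.
\end{proof}

We expand elements of $\cF$ in the monomials
\begin{equation}\label{eq_basis}
\prod_lz_l^{\alpha_l}\prod_i\frac{\beta_i^{4j_i}}{\Gamma(j_i+1)},\qquad\alpha_l\in\N,\quad j_i\in\tfrac14\N.
\end{equation}
A function in $\cF$ is $O\big(\exp(\frac12\sum|z_l|^2+\frac34\sum|w_i|)\big)$. By the Cauchy estimates and Stirling's formula, its coefficients decay exponentially in $(\alpha,j)$, because $\frac34<1$. So the sum of the coefficients is a continuous linear functional $\ell$ on $\cF$. Note that $\ell(z^\alpha w^j)=\prod_ij_i!$ for $j\in\N^m$.

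\subsection{The first block}

\begin{lemma}\label{lem_count}
The solutions of \eqref{eq_first} in $\cF$ are the multiples of a function $y_0\neq0$. The function $f_0=\Delta_1\cdots\Delta_my_0$ is a power series in $z$ and $w$ which converges in $\cF$, and
\begin{equation}\label{eq_count}
\ell(f_0)=\sum_\alpha\frac1{\alpha!}\left(\frac{2\pi^2\cosh\pi E(\alpha)}{\sinh^2\pi E(\alpha)}\right)^m,
\end{equation}
where the sum is over the common zeros $\alpha\in\N^n$ of $F_1,\ldots,F_m$.
\end{lemma}

\begin{proof}
On the coefficient of $z^\alpha$, the operators $p$ and $p_i$ act as the nonreal numbers $\ii E(\alpha)$ and $\ii E(\alpha)+2F_i(\alpha)$. For nonreal $s$, the operator $T(s)=\vartheta-w/2+s$ is triangular and invertible on formal power series in $\beta$. Hence each $\Pi_i$ is invertible on formal power series in $\zeta$.

The equations \eqref{eq_first} imply that $\Pi_1\cdots\Pi_my$ is a multiple of $e^{z_1+\cdots+z_n}$. So $y$ is a multiple of
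\[
y_0=\sum_{\alpha\in\N^n}\frac{z^\alpha}{\alpha!}\prod_i\Pi_i(\alpha)^{-1}1,
\]
where $\Pi_i(\alpha)$ denotes $\Pi_i$ with $N$ replaced by $\alpha$. Conversely, $y_0$ is a formal solution of \eqref{eq_first}.

\emph{Convergence.} For $g=\sum_jg_jw^j$ put $\|g\|=\sup_j(3/2)^jj!\,|g_j|$. Let $s$ be the value at $\alpha$ of one of $p$, $p_i$, $1-p$, $1-p_i$. By \eqref{eq_E},
\[
|j+s|\geq\tfrac45j+\tfrac35E(\alpha)-2|F_i(\alpha)|-1\geq\tfrac45(j+1).
\]
The coefficients of $u=T(s)^{-1}g$ satisfy $(j+s)u_j=g_j+u_{j-1}/2$. So the numbers $a_j=(3/2)^jj!\,|u_j|$ satisfy $a_j\leq\frac54\|g\|+\frac{15}{16}a_{j-1}$, with $a_{-1}=0$. Hence $\|u\|\leq20\|g\|$, uniformly in $\alpha$. It follows that the series $y_0$ and $f_0$ are majorized by a multiple of $\exp(\sum z_l+\frac23\sum w_i)$. As $\frac23<\frac34$, they converge in $\cF$.

\emph{Evaluation.} In one variable we have
\[
T(s)^{-1}1=\sum_{j\geq0}\frac{(w/2)^j}{s(s+1)\cdots(s+j)},\qquad
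\ell\big(T(s)^{-1}1\big)=\sum_{j\geq0}\frac{2^{-j}\,j!}{s(s+1)\cdots(s+j)}.
\]
The last series converges locally uniformly on $\C\setminus\Z$. For $\operatorname{Re}s>0$, Euler's beta integral shows that it equals
\[
\sum_{j\geq0}2^{-j}\int_0^1x^{s-1}(1-x)^j\,dx=2\int_0^1\frac{x^{s-1}}{1+x}\,dx.
\]
Using $\int_0^\infty x^{s-1}(1+x)^{-1}dx=\pi/\sin\pi s$ for $0<\operatorname{Re}s<1$, and analytic continuation, we obtain
\begin{equation}\label{eq_reflection}
\ell\big(T(s)^{-1}1+T(1-s)^{-1}1\big)=\frac{2\pi}{\sin\pi s}.
\end{equation}

Fix $\alpha$ and $i$. By the resolvent identity,
\[
\Delta_i(\alpha)\Pi_i(\alpha)^{-1}=T(1-p)^{-1}T(1-p_i)^{-1}-T(p)^{-1}T(p_i)^{-1}
\]
is the divided difference of $s\mapsto T(s)^{-1}+T(1-s)^{-1}$ at $p$ and $p_i$, which is the derivative if $p=p_i$. By \eqref{eq_reflection}, $\ell(\Delta_i(\alpha)\Pi_i(\alpha)^{-1}1)$ is the corresponding divided difference of $2\pi/\sin\pi s$.

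If $F_i(\alpha)\neq0$, this is zero, because $p_i-p$ is a nonzero even integer. If $F_i(\alpha)=0$, it is the derivative at $s=\ii E(\alpha)$, which equals $2\pi^2\cosh\pi E(\alpha)/\sinh^2\pi E(\alpha)$. Multiplying over $i$ and summing over $\alpha$ gives \eqref{eq_count}.
\end{proof}

\subsection{The second block}

\begin{lemma}\label{lem_second}
\mbox{}
\begin{enumerate}
\item $\ell\circ R_a=0$ on $\cF$, for every $a$.
\item If $v_a\in\cF$ satisfy $L_av_b=L_bv_a$ and $\sum_aR_av_a=0$, then all $v_a$ vanish.
\item Every polynomial $f$ in $z$ and $w$ with $\ell(f)=0$ has the form $\sum_aR_aL_a\psi$ for a polynomial $\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a single variable, and let $\omega_j$ be the factor $z^j$ or $\beta^{4j}/\Gamma(j+1)$ of \eqref{eq_basis}. Then
\[
R\omega_j=\rho_j(\omega_{j+1}-\omega_j),\qquad L\omega_j=\lambda_j\omega_{j-1}.
\]
For a variable $z$ we have $\rho_j=1$ and $\lambda_j=j^8$. For a variable $\beta$ we have $\rho_j=j+1$, and $\lambda_j=4(4j-1)(4j-2)(4j-3)$ if $j\geq1$, while $\lambda_j=0$ if $j<1$. In both cases $\lambda_{j+1}>\lambda_j\geq0$. The formula for $R$ gives (1), and
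\begin{equation}\label{eq_RL}
RL\omega_j=\lambda_j\rho_{j-1}(\omega_j-\omega_{j-1}),\qquad LR\omega_j=\rho_j(\lambda_{j+1}\omega_j-\lambda_j\omega_{j-1}).
\end{equation}

(2). Apply $L_b$ to $\sum_aR_av_a=0$. Since $L_b$ commutes with $R_a$ for $a\neq b$, we get
\[
\Big(L_bR_b+\sum_{a\neq b}R_aL_a\Big)v_b=0.
\]
Let $(c_{IK})$ be the matrix of this operator in the basis \eqref{eq_basis}, and let $(x_K)$ be the coefficients of $v_b$. By \eqref{eq_RL}, we have $c_{KK}>\sum_{I\neq K}|c_{IK}|$ for every $K$, and $c_{KK}$ grows polynomially. The equation gives
\[
\sum_Ic_{II}|x_I|\leq\sum_K\sum_{I\neq K}|c_{IK}|\,|x_K|.
\]
Both sums are finite, since $x$ decays exponentially. Hence $x=0$.

(3). By \eqref{eq_RL}, $\sum_aR_aL_a$ acts triangularly on the polynomials in $z$ and $w$ of degree at most $d$. Its only zero diagonal entry belongs to the constant monomial. Its image therefore has codimension at most $1$. By (1), the image is the kernel of $\ell$.
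\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_diophantine}]
Let $P$ be the graded system which Lemma~\ref{lem_transfer} attaches to $\mathsf S$.

\emph{Case 1. The $F_i$ have a common zero in $\N^n$.} Then $\ell(f_0)>0$, by \eqref{eq_count}. Let $(y,v)$ be a solution of $\mathsf S$ in $\cF$. By Lemma~\ref{lem_count}, $y=\gamma y_0$ for some $\gamma\in\C$. Applying $\ell$ to the last equation in \eqref{eq_second} gives $\gamma\,\ell(f_0)=0$. So $y=0$, and then $v=0$ by Lemma~\ref{lem_second}(2). By Lemma~\ref{lem_transfer}(1), $P$ is Rockland.

\emph{Case 2. The $F_i$ have no common zero in $\N^n$.} Then $\ell(f_0)=0$. Subtract from each Taylor polynomial of $f_0$ its value under $\ell$. This gives polynomials $f_j$, $j\geq1$, in $z$ and $w$, with $\ell(f_j)=0$ and $f_j\to f_0$ in $\cF$. By Lemma~\ref{lem_second}(3) we may write $f_j=\sum_aR_aL_a\psi_j$. The tuple $u^{(j)}=(y_0,(L_a\psi_j)_a)$ satisfies every equation of $\mathsf S$ except the last, where the error is $f_j-f_0$. So $\mathsf Su^{(j)}\to0$ in $\cF$, while the first entry of $u^{(j)}$ is the fixed function $y_0\neq0$. By Lemma~\ref{lem_transfer}(2), $P$ is not Rockland.
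\end{proof}

\begin{thebibliography}{KMX21}

\bibitem[DH22]{dh} S.~Dave and S.~Haller, \emph{Graded hypoellipticity of BGG sequences}, Ann. Global Anal. Geom. \textbf{62} (2022); arXiv:1705.01659.

\bibitem[DL84]{dl} J.~Denef and L.~Lipshitz, \emph{Power series solutions of algebraic differential equations}, Math. Ann. \textbf{267} (1984), 213--238.

\bibitem[Dix63]{dixmier} J.~Dixmier, \emph{Repr\'esentations irr\'eductibles des alg\`ebres de Lie nilpotentes}, An. Acad. Brasil. Ci. \textbf{35} (1963), 491--519.

\bibitem[FS74]{fs} G.~B. Folland and E.~M. Stein, \emph{Estimates for the $\bar\partial_b$ complex and analysis on the Heisenberg group}, Comm. Pure Appl. Math. \textbf{27} (1974), 429--522.

\bibitem[Hei74]{heintze} E.~Heintze, \emph{On homogeneous manifolds of negative curvature}, Math. Ann. \textbf{211} (1974), 23--34.

\bibitem[HK98]{hk} J.~Heinonen and P.~Koskela, \emph{Quasiconformal maps in metric spaces with controlled geometry}, Acta Math. \textbf{181} (1998), 1--61.

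\bibitem[HN79]{hn} B.~Helffer and J.~Nourrigat, \emph{Caract\'erisation des op\'erateurs hypoelliptiques homog\`enes invariants \`a gauche sur un groupe de Lie nilpotent gradu\'e}, Comm. Partial Differential Equations \textbf{4} (1979), 899--958.

\bibitem[KMX20]{kmx1} B.~Kleiner, S.~M\"uller, and X.~Xie, \emph{Pansu pullback and rigidity of mappings between Carnot groups}, arXiv:2004.09271.

\bibitem[KMX21]{kmx2} B.~Kleiner, S.~M\"uller, and X.~Xie, \emph{Sobolev mappings between nonrigid Carnot groups}, arXiv:2112.01866.

\bibitem[Mat93]{mat} Yu.~V. Matiyasevich, \emph{Hilbert's tenth problem}, MIT Press, Cambridge, MA, 1993.

\bibitem[NW22]{nw} S.~Nicolussi Golo and B.~Warhurst, \emph{Jet spaces on Carnot groups}, arXiv:2201.04534.

\bibitem[OW11]{ow} A.~Ottazzi and B.~Warhurst, \emph{Contact and 1-quasiconformal maps on Carnot groups}, J. Lie Theory \textbf{21} (2011), 787--811.

\bibitem[Pan89]{pansu} P.~Pansu, \emph{M\'etriques de Carnot-Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. (2) \textbf{129} (1989), 1--60.

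\bibitem[Pau96]{paulin} F.~Paulin, \emph{Un groupe hyperbolique est d\'etermin\'e par son bord}, J. London Math. Soc. (2) \textbf{54} (1996), 50--74.

\bibitem[RR00]{rr} H.~M. Reimann and F.~Ricci, \emph{The complexified Heisenberg group}, Proceedings on Analysis and Geometry (Novosibirsk, 1999), Sobolev Inst. Math., Novosibirsk, 2000, 465--480.

\bibitem[War05]{warhurst} B.~Warhurst, \emph{Jet spaces as nonrigid Carnot groups}, J. Lie Theory \textbf{15} (2005), 341--356.

\bibitem[Xie15]{xie} X.~Xie, \emph{Quasi-conformal maps on model filiform groups}, Michigan Math. J. \textbf{64} (2015); arXiv:1308.3027.

\end{thebibliography}

\end{document}
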